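\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}
\usepackage[T1]{fontenc}
\usepackage{yhmath}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{defn}[thm]{Definition}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{ques}[thm]{Question}

\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Spec}{Spec}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\G}{\mathcal{G}}
\renewcommand{\O}{\mathcal{O}}

\begin{document}
\title{Holonomic elliptic difference modules}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the elliptic analogue of Bernstein's theorem on holonomic systems: on the powers of an elliptic curve, holonomic difference modules have finite length and are preserved by inverse images, direct images, tensor products and duality. We also prove the elliptic Ore--Sato theorem and the elliptic form of the Wilf--Zeilberger conjecture in any number of variables. As a consequence, every balanced, non-resonant elliptic hypergeometric integral satisfies a difference system of finite rank. For integrands in general position we compute the rank of the twisted cohomology.
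\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
This paper develops a theory of holonomic systems of difference equations whose coefficients are elliptic functions of several variables. We use it to extend the basic finiteness theorems on hypergeometric functions to the elliptic level.

Bernstein \cite{Be} proved that holonomic modules over the Weyl algebra have finite length and remain holonomic under restriction and integration. Parallel theories exist for difference equations \cite{LS} and $q$-difference equations \cite{Sa,GL} with rational coefficients. They underlie the theorem of Wilf and Zeilberger \cite{WZ} that sums and integrals of proper hypergeometric terms satisfy recurrences in their parameters. The terms themselves are classified by the Ore--Sato theorem (see the appendix to \cite{Sato}). The conjecture of \cite{WZ} that a term is holonomic exactly when it is proper was proved by Payne and by Abramov--Petkov\v{s}ek \cite{AP}; see \cite{CK} for its history and the mixed case.

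Elliptic hypergeometric functions \cite{Sp1} form the level above the ordinary and the $q$-hypergeometric ones. They include the superconformal indices of four-dimensional gauge theories \cite{DO}. Difference equations for them have been found family by family, notably for integrals of type $BC_n$ \cite{Ra1,RS,IN}, and there is a detailed geometric theory of elliptic difference equations in one variable \cite{Ra3}. Spiridonov \cite{Sp2} describes the general ordinary and $q$-hypergeometric terms in several variables, but the general elliptic term in one variable only. To our knowledge, neither Bernstein's theorem nor the results on terms and integrals listed above have been established in general at the elliptic level. We prove them here.

Let $E$ be an elliptic curve with a point $\eta$ of infinite order. A \emph{difference module} on $E^n$ is a quasi-coherent sheaf which is equivariant for the translations by $\Z^n\eta$. No non-empty affine open subset is invariant, so there is no obvious substitute for the Weyl algebra or for its Fourier transform. We call a difference module \emph{holonomic} if it is finitely generated and stays so on the generic fibre of each coordinate projection.

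\begin{thm}[Theorems \ref{equiv} and \ref{stable}]
Holonomic difference modules have finite length. They are preserved by tensor products, by duality, and by inverse and direct images along every map $E^m\to E^n$ given by an integer matrix and a translation. They form the largest class of finitely generated modules that is preserved by inverse images and extensions of the ground field.
\end{thm}

Now take $E=\C^*/p^\Z$ and $\eta=q$, where $0<|p|,|q|<1$ and $p,q$ are multiplicatively independent. A non-zero meromorphic function $\Phi$ on $(\C^*)^n$ is an \emph{elliptic hypergeometric term} if the ratios $\Phi(q^\lambda x)/\Phi(x)$, $\lambda\in\Z^n$, are $p$-elliptic, that is, rational functions on $E^n$. Let $\Gamma$ be the elliptic gamma function.

\begin{thm}[Theorem \ref{oresato}]
Every elliptic hypergeometric term has the form
\[
\Phi(x)=C(x)R(x)\prod_{j=1}^s\Gamma(t_jx^{w_j}),\qquad t_j\in\C^*,\ w_j\in\Z^n\setminus\{0\},
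\]
where $C$ is $q$-elliptic and $R$ is $p$-elliptic. It generates a holonomic module if and only if all poles of $R$ lie on divisors of the form $x^w=\mathrm{const}$.
\end{thm}

\begin{thm}[Theorem \ref{integrals}]
Let $I(y)$ be a balanced, non-resonant elliptic hypergeometric integral, in any number of integration variables, with parameters $y\in(\C^*)^r$. Then the functions $I(q^\kappa y)$, $\kappa\in\Z^r$, span a finite-dimensional space over the field generated by the theta functions of $y$ with nome $p$.
\end{thm}

\begin{thm}[Theorem \ref{rank}]
For a term $\prod_j\Gamma(t_jx^{w_j})$ in general position, the twisted cohomology has rank
\[
\sum_J|\det(w_j)_{j\in J}|^3.
\]
Here $J$ runs over the sets of $n$ indices such that the cone spanned by $(w_j)_{j\in J}$ contains a fixed generic vector.
\end{thm}

The last result is an elliptic counterpart of Aomoto's work on Jackson integrals \cite{Ao}.

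Several of our techniques come from elsewhere. Caro \cite{Ca} defined a class of arithmetic $\mathcal{D}$-modules by asking that coherence survive certain operations, so that proper direct images can be treated by base change. Bode \cite{Bo} has done the same on rigid analytic spaces. We use this device for direct images and duality. For inverse images we use Bernstein's bounded multiplicity argument \cite{Be}, with a dimension theory built from graded sheaves twisted by automorphisms, as in \cite{AV}. Classifying terms by group cohomology is Sato's method \cite{Sato}.

Section 2 introduces difference modules and the operations on them. Section 3 contains the dimension theory, and section 4 the stability theorem. Section 5 treats terms and integrals. Section 6 gives examples and questions.

\subsection*{Conventions and notation}
We fix a field $k$, an elliptic curve $E$ over $k$, and a point $\eta\in E(k)$ of infinite order. In particular $k$ is infinite. For $\lambda\in\Z^n$ and a sheaf $F$ on $E^n$, we write $\lambda F$ for the pullback of $F$ under translation by $\lambda\eta$. The shift by the $i$th basis vector $e_i$ is $\sigma_i$. We put $B_N=[-N,N]^n\cap\Z^n$, and $\N$ contains $0$.

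Let $L_j$ be the pullback of $\O_E(3[0])$ under the $j$th projection, and let $L=L_1\otimes\dots\otimes L_n$, a very ample line bundle. If $F$ is coherent and $A$ is a globally generated line bundle, then
\begin{equation}\label{mono}
h^0(F)\leq h^0(F\otimes A),
\end{equation}
because a general section of $A$ vanishes at no associated point of $F$.

\section{Difference modules}
\subsection{Finite generation}
\begin{defn}
A \textbf{difference module} on $E^n$ is a $\Z^n$-equivariant quasi-coherent sheaf $M$. It is \textbf{finitely generated} if $M=\sum_\lambda\lambda F$ for some coherent subsheaf $F$.
\end{defn}
The forgetful functor has the exact left adjoint $\Ind F=\bigoplus_\lambda\lambda F$. Every difference module is a quotient of a direct sum of modules $\Ind(L^{-m})$, so it has an $\O$-flat resolution.

Remove from $E$ the $\Z\eta$-orbits of a non-empty finite set of closed points. What remains is an inverse limit of affine open subsets, hence an affine scheme. A product $U=\Spec R$ of $n$ such schemes is called a \textbf{chart}. It is invariant under $\Z^n$, and we put $D_U=R\rtimes\Z^n$.

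The fibre product of two charts over $E^n$ is a chart. Finitely many charts form a faithfully flat cover, since $0$ and a non-zero torsion point have different orbits. By descent, a difference module is the same as a family of $D_U$-modules $M(U)$ compatible with restriction. As $M$ is the union of its coherent subsheaves, it is finitely generated if and only if the $M(U)$ are.

\begin{lem}\label{noeth}
The ring $D_U$ is Noetherian of finite global dimension. Submodules of finitely generated difference modules are finitely generated. The latter also holds for $\Z^m\times\Z^n$-equivariant sheaves, where $\Z^m$ acts trivially on $E^n$.
\end{lem}
\begin{proof}
Write $R=\bigcup R_N$, where $\Spec R_N$ is a decreasing sequence of affine open subsets of $E^n$. Every ideal of $R_N$ is generated by its intersection with $R_0$, so the same is true in $R$. Thus $R$ is Noetherian. Its local rings are local rings of $E^n$, so it has global dimension at most $n$. Now apply \cite[1.4.5, 7.5.3]{MR} to the iterated skew Laurent rings $R\rtimes\Z^n$ and $R\rtimes\Z^{m+n}$.
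\end{proof}

\subsection{The operations}
An \textbf{affine map} $f:E^m\to E^n$ is a map $f(x)=ux+c$, with $u$ an integer matrix and $c\in E^n(k)$. It is equivariant with respect to $u:\Z^m\to\Z^n$. Hence $\mathrm{L}f^*$, like $\otimes^{\mathrm{L}}_\O$ and $\boxtimes$, operates on difference modules.

We factor $f=\pi gi$, where
\begin{equation}\label{factor}
i(x)=(x,0),\qquad g(x,y)=(x,y+f(x)),\qquad \pi(x,y)=y.
\end{equation}
The direct image is $f_+=\pi_+g_+i_+$. Here $i_+M=\bigoplus_{\lambda\in 0\times\Z^n}\lambda\,i_*M$ and $g_+=(g^{-1})^*$, while $\pi_+M$ is the Koszul complex of $\sigma_1-1,\dots,\sigma_m-1$ on $\mathrm{R}\pi_*M$. The cohomology modules of $\pi_+M$ are thus finite extensions of subquotients of the modules
\[
\pi^{a,b}M=H_a(\Z^m,\mathrm{R}^b\pi_*M).
\]

Let $M$ be finitely generated. We make $\Ext^i_{D_U}(M(U),D_U)$ a left module through the anti-involution of $D_U$ which fixes $R$ and inverts the shifts. For a smaller chart $U'=\Spec R'$, the ring $D_{U'}=R'\otimes_RD_U=D_U\otimes_RR'$ is flat over $D_U$ on both sides. These Ext modules are therefore compatible with restriction, and define a finitely generated difference module $\E^i(M)$.

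For $S\subseteq\{1,\dots,n\}$, the generic fibre of $E^n\to E^S$ is $E^{n-|S|}$ over the field $K_S=k(E^S)$. The restriction $M_S$ of $M$ to this fibre is a difference module for the shifts $\sigma_j$, $j\notin S$. The functor $M\mapsto M_S$ is exact, and $(M_S)_{S'}=M_{S\cup S'}$ for disjoint $S,S'$.

\begin{prop}\label{proper}
Let $\pi:E^m\times E^n\to E^n$ be the projection. If $M$ is finitely generated, so is $\pi^{a,b}M$. If $S$ is a set of coordinates of $E^n$, then $(\pi^{a,b}M)_S\cong\pi^{a,b}(M_S)$.
\end{prop}
\begin{proof}
We show by descending induction on $b$ that $\mathrm{R}^b\pi_*M$ is finitely generated under $\Z^m\times\Z^n$. It vanishes for $b>m$. Choose an exact sequence $0\to M'\to\Ind F\to M\to0$ with $F$ coherent, and consider
\[
\mathrm{R}^b\pi_*\Ind F\to\mathrm{R}^b\pi_*M\to\mathrm{R}^{b+1}\pi_*M'.
\]
The first term is generated by the coherent sheaf $\mathrm{R}^b\pi_*F$. The last is finitely generated by induction. Lemma \ref{noeth} gives the claim.

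Now $\pi^{a,b}M$ is a subquotient of a finite sum of copies of $\mathrm{R}^b\pi_*M$, and $\Z^m$ acts trivially on it. So it is finitely generated under $\Z^n$. The last statement is flat base change.
\end{proof}

\begin{lem}\label{dualfibre}
Suppose that $M$ and $M_S$ are finitely generated. Then $\E^i(M)_S$ is isomorphic to $\E^{i-|S|}(M_S)$ on the generic fibre of each chart. In particular it is finitely generated.
\end{lem}
\begin{proof}
The generic fibre of a chart $U$ is a chart over $K_S$. Let $D'$ be its skew group ring, let $D''=D'\rtimes\Z^S$, and let $P$ be the module of sections of $M_S$. Since $D''$ is flat over $D_U$ on both sides, the sections of $\E^i(M)_S$ are $\Ext^i_{D''}(P,D'')$. Consider the spectral sequence
\[
H^a(\Z^S,\Ext^b_{D'}(P,D''))\Rightarrow\Ext^{a+b}_{D''}(P,D'').
\]
As $P$ is finitely generated over $D'$, we have $\Ext^b_{D'}(P,D'')=\bigoplus_{\mu\in\Z^S}\Ext^b_{D'}(P,D'\mu)$. The group $\Z^S$ permutes the summands simply transitively. Its cohomology is therefore concentrated in degree $|S|$, where it equals $\Ext^b_{D'}(P,D')$ as a right $D'$-module.
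\end{proof}

\section{Dimension and multiplicity}
\subsection{Hilbert polynomials}
Fix $\beta_1,\dots,\beta_r\in\Z^n$. A \textbf{graded system} is a sequence $(G_N)_{N\geq0}$ of coherent sheaves with commuting maps $T_j:\beta_jG_N\to G_{N+1}$. It is \textbf{finite} if the images of the $T_j$ span $G_{N+1}$ for all large $N$.

\begin{lem}\label{graded}
Let $(G_N)$ be a finite graded system.
\begin{enumerate}[(i)]
\item Every subsystem is finite.
\item There is a polynomial in $(N,m)$ which equals $\chi(G_N\otimes L^m)$ for all large $N$ and all $m$.
\item There is $m_0$ such that $H^i(G_N\otimes L^m)=0$ for all $i>0$, $m\geq m_0$ and $N\geq0$.
\end{enumerate}
\end{lem}
\begin{proof}
(i) On a chart, a finite system is a finitely generated graded module over the skew polynomial ring $R[T_1,\dots,T_r]$, which is Noetherian \cite[1.2.9]{MR}.

(ii) We use induction on $r$. For $r=0$ we have $G_N=0$ for large $N$. In general, the kernel and cokernel of $T_r$ are finite systems for $T_1,\dots,T_{r-1}$. Translates of $L$ are algebraically equivalent to $L$, so $\chi(\beta_rG_N\otimes L^m)=\chi(G_N\otimes L^m)$. Hence $\chi(G_{N+1}\otimes L^m)-\chi(G_N\otimes L^m)$ is a polynomial for large $N$.

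(iii) The translates of a coherent sheaf $F$ form a flat family over $E^n$. Serre vanishing thus holds uniformly for them:
\begin{equation}\label{serre}
H^i(\lambda F\otimes L^m)=0\qquad(i>0,\ m\geq m_0(F),\ \lambda\in\Z^n).
\end{equation}
The system $G$ is a quotient of the system freely generated by finitely many of the $G_N$. The terms of this free system are direct sums of translates of finitely many sheaves, so it satisfies (iii). If $G'$ is the kernel, then $H^i(G_N\otimes L^m)$ embeds in $H^{i+1}(G'_N\otimes L^m)$ for $i>0$ and large $m$, uniformly in $N$. Since $G'$ is finite, we conclude by descending induction on $i$.
\end{proof}

For a coherent subsheaf $F$ of a difference module $M$, put $F_N=\sum_{\lambda\in B_N}\lambda F$. This is a finite graded system, with the $\beta_j$ running through $B_1$.

\begin{cor}\label{span}
Let $P$ be coherent and let $P\to M$ be a map with image $F$. There is $m_0$ such that
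\[
\bigoplus_{\lambda\in B_N}H^0(\lambda P\otimes L^m)\to H^0(F_N\otimes L^m)
\]
is surjective for all $m\geq m_0$ and all $N$. Moreover $h^0(F_N)=O(N^n)$.
\end{cor}
\begin{proof}
Apply Lemma \ref{graded} to the kernels of $\bigoplus_{\lambda\in B_N}\lambda P\to F_N$. For the last claim, fix a large $m$. By \eqref{mono} and \eqref{serre}, $h^0(F_N)\leq|B_N|\,\chi(P\otimes L^m)$.
\end{proof}

A \textbf{good filtration} of $M$ is an exhaustive filtration by coherent subsheaves $F_N$ with $\sum_{\beta\in B_1}\beta F_N\subseteq F_{N+1}$, with equality for large $N$. Every finitely generated module has one. By Lemma \ref{graded}, the function
\[
h(N)=h^0(F_N\otimes L^N)
\]
is a polynomial for large $N$. Two good filtrations satisfy $F_N\subseteq F'_{N+c}$ and $F'_N\subseteq F_{N+c}$ for some $c$. By \eqref{mono}, the leading term of $h$ therefore depends only on $M$.

\begin{defn}
The \textbf{dimension} $d(M)$ is the degree of $h$. A difference module on $E^n$ is of \textbf{minimal dimension} if it is finitely generated and $d(M)\leq n$. Its \textbf{multiplicity} is then the integer $e(M)=n!\lim h(N)/N^n$.
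\end{defn}

\begin{lem}\label{formal}
Modules of minimal dimension form a Serre subcategory, on which $e$ is additive. They are preserved by field extensions, by $\boxtimes$ and by affine automorphisms. If $i(x)=(x,0)$, then $i_+P$ is of minimal dimension if and only if $P$ is.
\end{lem}
\begin{proof}
A good filtration induces good filtrations on submodules and quotients, and by Lemma \ref{graded}(iii) the functions $h$ add up for large $N$. The function $h$ is unchanged by field extensions. It is multiplicative under $\boxtimes$ by the K\"unneth formula.

Let $g$ be an affine automorphism with matrix $u\in GL_n(\Z)$. Choose $c$ such that $uB_1\subseteq B_c$ and $L^c\otimes g_*L^{-1}$ is globally generated. Then $h_{g^*M}(N)\leq h_M(cN)$ for the filtrations generated by $g^*F$ and $F$.

Finally, it suffices to treat $i:E^{n-1}\to E^n$. Every coherent subsheaf of $i_+P$ lies in a finite sum of translates of $i_*F$, for some coherent $F\subseteq P$. So $i_+P$ is finitely generated if and only if $P$ is. In that case $h_{i_+P}(N)=(2N+1)h_P(N)$.
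\end{proof}

\subsection{Bernstein's inequality}
A \textbf{linear subvariety} is the image of an affine map. Let $k$ be algebraically closed and let $Z\subseteq E^n$ be an irreducible closed subvariety, with stabiliser $\Lambda_Z\subseteq\Z^n$ of rank $s$. A basis of $\Lambda_Z$ defines a homomorphism $E^s\to E^n$ with finite kernel. Since $(\Z\eta)^s$ is dense in $E^s$, the image of this homomorphism stabilises $Z$. Hence
\begin{equation}\label{stab}
\operatorname{rank}\Lambda_Z\leq\dim Z,\quad\text{with equality only if $Z$ is linear.}
\end{equation}

\begin{prop}\label{bernstein}
If $M\neq0$ is finitely generated, then $d(M)\geq n$. If $d(M)=n$ and $k$ is algebraically closed, then the closure of every associated point of $M$ is linear.
\end{prop}
\begin{proof}
We may assume that $k$ is algebraically closed. Let $Z$ be the closure of an associated point. Then $M$ contains a coherent $\O_Z$-module with non-zero generic stalk, and hence a subsheaf $G\cong\O_Z\otimes L^{-m}$.

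Every non-zero subsheaf of $G$ has support $Z$. So a sum of translates of $G$ with distinct supports is direct. The box $B_N$ meets at least a constant times $N^{n-s}$ cosets of $\Lambda_Z$, where $s=\operatorname{rank}\Lambda_Z$. By \eqref{serre}, $h^0(\lambda G\otimes L^N)=\chi(G\otimes L^N)$ for large $N$, a polynomial of degree $\dim Z$. Thus $d(M)\geq n-s+\dim Z$, and both claims follow from \eqref{stab}.
\end{proof}

\begin{cor}\label{criterion}
Let $M$ be a difference module whose finitely generated submodules are all of minimal dimension, with multiplicity at most $C$. Then $M$ has length at most $C$ and is of minimal dimension.
\end{cor}
\begin{proof}
By Proposition \ref{bernstein}, the multiplicity grows by at least $1$ along each strict inclusion of finitely generated submodules.
\end{proof}

\subsection{Inverse images}
\begin{prop}\label{inverse}
If $f$ is an affine map and $M$ is of minimal dimension, then so is every $\mathrm{L}_af^*M$.
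\end{prop}
\begin{proof}
The module $\O$ is of minimal dimension, and $\pi^*M=\O\boxtimes M$. By \eqref{factor} and Lemma \ref{formal}, it is enough to treat the embedding $i:E^{n-1}\to E^n$ of the divisor $x_n=0$.

Let $\Delta_N=\sum_{|j|\leq N}\{x_n=j\eta\}$ and $\G=\bigcup_N\O(\Delta_N)$. This is an $\O$-flat difference module. Taking residues against an invariant differential identifies $\G/\O$ with $i_+\O$. We obtain an exact sequence
\[
0\to i_+\mathrm{L}_1i^*M\to M\to M\otimes\G\to i_+i^*M\to0.
\]
By Lemma \ref{formal}, it remains to show that $M\otimes\G$ is of minimal dimension.

Let $(F_N)$ be a good filtration of $M$, with function $h$. Fix $c$, and let $G$ be the image of $P=F_c(\Delta_c)$ in $M\otimes\G$. For $\lambda\in B_N$, the map $\lambda P\to M\otimes\G$ factors through $F_{N+c}(\Delta_{N+c})$. By Corollary \ref{span}, for large $N$,
\[
h^0(G_N\otimes L^N)\leq h^0(F_{N+c}(\Delta_{N+c})\otimes L^N)\leq h(2N+c+1).
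\]
The second inequality follows from \eqref{mono}, since $L^{N+c+1}(-\Delta_{N+c})$ is globally generated.

So the submodule generated by $G$ is of minimal dimension, with multiplicity at most $2^ne(M)$. This bound is independent of $c$, and these submodules exhaust $M\otimes\G$. Corollary \ref{criterion} applies.
\end{proof}

\section{Holonomic difference modules}
\begin{defn}
A difference module $M$ on $E^n$ is \textbf{holonomic} if $M_S$ is finitely generated for every $S\subseteq\{1,\dots,n\}$, including $S=\emptyset$.
\end{defn}

\begin{thm}\label{equiv}
The following are equivalent.
\begin{enumerate}[(i)]
\item $M$ is holonomic.
\item $M$ is of minimal dimension.
\item For every field extension $k'/k$ and every affine map $f$ over $k'$, the module $f^*(M\otimes_kk')$ is finitely generated.
\end{enumerate}
\end{thm}
\begin{proof}
Proposition \ref{inverse} shows that (ii) implies (iii). The module $M_S$ is the inverse image of $M\otimes_kK_S$ under the affine map which sets the coordinates in $S$ equal to the generic point of $E^S$. So (iii) implies (i).

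We prove that (i) implies (ii) by induction on $n$, the case $n=0$ being trivial. Let $F$ be a coherent subsheaf generating $M$, and fix $j$. The module $M_{\{j\}}$ is holonomic, hence of minimal dimension by induction. Choose a coherent $G\supseteq F_{\{j\}}$ generating it.

The shift $\sigma_j$ acts on $M_{\{j\}}$, semilinearly over $K_{\{j\}}$, and commutes with the other shifts. We have $\sigma_j^{\pm1}G\subseteq G_c$ for some $c$. Hence $\sigma_j^lG\subseteq G_{c|l|}$ for all $l$, and $(F_N)_{\{j\}}\subseteq G_{(c+1)N}$. It follows that
\begin{equation}\label{fibrebound}
h^0\bigl((F_N\otimes L^N)_{\{j\}}\bigr)=O(N^{n-1}).
\end{equation}

A coherent sheaf $V$ of generic rank $\rho$ on $E$ satisfies $h^0(V(3[0]))\leq h^0(V)+3\rho$. Apply this to the direct image of $F_N\otimes A$ under the $j$th projection, where $A$ is a line bundle. We get
\[
h^0(F_N\otimes A\otimes L_j)\leq h^0(F_N\otimes A)+3h^0\bigl((F_N\otimes A)_{\{j\}}\bigr).
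\]
Now pass from $A=\O$ to $A=L^N$ in $nN$ steps, each of which tensors with one $L_j$. By \eqref{mono} and \eqref{fibrebound}, each step adds $O(N^{n-1})$. The initial value $h^0(F_N)$ is $O(N^n)$ by Corollary \ref{span}. Thus $h(N)=O(N^n)$.
\end{proof}

\begin{thm}\label{stable}
Let $f$ be an affine map.
\begin{enumerate}[(i)]
\item Holonomic modules form a Serre subcategory, and each has finite length.
\item If $M$ and $M'$ are holonomic, so are the cohomology modules of $\mathrm{L}f^*M$ and of $M\otimes^{\mathrm{L}}_\O M'$.
\item If $M$ is holonomic, so are the cohomology modules of $f_+M$.
\item If $M$ is holonomic on $E^n$, then $\E^i(M)=0$ for $i\neq n$. The functor $\DD=\E^n$ is an exact duality on holonomic modules, with $\DD^2\cong\mathrm{id}$.
\end{enumerate}
\end{thm}
\begin{proof}
By Theorem \ref{equiv}, parts (i) and (ii) follow from section 3. For the tensor product, restrict $M\boxtimes M'$ to the diagonal.

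(iii) The functors $i_+$ and $g_+$ are covered by Lemma \ref{formal}. By Proposition \ref{proper}, $(\pi^{a,b}M)_S\cong\pi^{a,b}(M_S)$ is finitely generated for every $S$. So $\pi^{a,b}M$ is holonomic.

(iv) By Lemma \ref{dualfibre}, every $\E^i(M)$ is holonomic. We prove the vanishing by induction on $n$, the case $n=0$ being clear. For $i\neq n$, the same lemma gives $\E^i(M)_{\{j\}}=0$ for all $j$. Thus $\E^i(M)$ is generated by a sheaf with finite support.

The translates of a closed point $x$ are distinct, so $\Ind k(x)$ is simple. Hence $\E^i(M)$, for $i\neq n$, is a finite extension of modules $\Ind k(x)$. On a chart, $\Ext^l_{D_U}(D_U\otimes_Rk(x),D_U)=\Ext^l_R(k(x),D_U)$ vanishes for $l\neq n$, because $D_U$ is free over the regular ring $R$.

Fix a chart and write $X^\vee=\mathrm{RHom}_{D_U}(X,D_U)[n]$. By Lemma \ref{noeth}, this is a duality on bounded complexes of finitely generated modules. Put $X=M(U)^\vee$. We have just seen that $H^a(X)^\vee$ is concentrated in degree $0$ for $a\neq0$.

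Suppose that the lowest non-zero cohomology of $X$ is in degree $a<0$. The map $H^a(X)[-a]\to X$ then dualises to a non-zero map $M(U)\to H^a(X)^\vee[a]$. This is impossible, as there are no negative Ext groups between modules. If the highest non-zero cohomology is in degree $b>0$, we get a non-zero map $H^b(X)^\vee[b]\to M(U)$, which is impossible for the same reason. So $X$ is concentrated in degree $0$. Exactness and biduality follow on each chart, and the biduality maps are compatible with restriction.
\end{proof}

\section{Elliptic hypergeometric terms}
Let $0<|p|,|q|<1$ be multiplicatively independent, and take $E=\C^*/p^\Z$ and $\eta=q$. We write $x^w=\prod x_i^{w_i}$ and $q^\lambda x=(q^{\lambda_i}x_i)_i$. The theta function and the elliptic gamma function \cite{Ru} are
\[
\theta(z;p)=\prod_{a\geq0}(1-p^az)(1-p^{a+1}/z),\qquad
\Gamma(z)=\prod_{a,b\geq0}\frac{1-p^{a+1}q^{b+1}/z}{1-p^aq^bz}.
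\]
They satisfy $\theta(pz;p)=-z^{-1}\theta(z;p)$ and
\begin{equation}\label{gamma}
\Gamma(qz)=\theta(z;p)\Gamma(z),\qquad\Gamma(pz)=\theta(z;q)\Gamma(z),\qquad\Gamma(z)\Gamma(pq/z)=1.
\end{equation}

For $u\in\Z^n\setminus\{0\}$, a \textbf{divisor of direction $u$} is the pullback of a rational point under $u:E^n\to E$. The next lemma holds over any ground field $k$.

\begin{lem}\label{rankone}
Let $M$ be a submodule of a difference module of the form $k(E^n)\Phi$. Let $\Delta_N$, $N\geq0$, be sums of $O(N+1)$ divisors whose directions lie in a fixed finite set. Suppose that for each coherent $F\subseteq M$ there is $c$ with $F_N\subseteq\O(\Delta_{N+c})\Phi$ for all $N$. Then $M$ is holonomic.
\end{lem}
\begin{proof}
Two divisors of the same direction differ by an element of $\Pic^0$, and $L\otimes P$ is globally generated for all $P\in\Pic^0$. So there is $l$ such that $L^l(-Z)$ is globally generated for each divisor $Z$ in question. By \eqref{mono}, $h^0(F_N\otimes L^N)\leq C(N+c+1)^n$, with $C$ independent of $F$. Apply Corollary \ref{criterion} and Theorem \ref{equiv}.
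\end{proof}

\subsection{The structure of terms}
Let $\Phi$ be an elliptic hypergeometric term, with ratios $h_\lambda(x)=\Phi(q^\lambda x)/\Phi(x)$. It generates the difference module $M(\Phi)=\sum_\lambda\O h_\lambda\Phi\subseteq\C(E^n)\Phi$.

\begin{thm}\label{oresato}
\leavevmode
\begin{enumerate}[(i)]
\item We can write $\Phi=CR\prod_{j=1}^s\Gamma(t_jx^{w_j})$, where $C$ is $q$-elliptic, $R$ is $p$-elliptic, $t_j\in\C^*$ and $w_j\in\Z^n\setminus\{0\}$.
\item For any such expression, $M(\Phi)$ is holonomic if and only if every component of the polar divisor of $R$ is linear.
\end{enumerate}
\end{thm}
\begin{proof}
(i) \emph{Step 1: the divisors.} The map $\gamma_\lambda=\operatorname{div}h_\lambda$ is a $1$-cocycle of $\Z^n$ with values in the group of divisors. This group is the direct sum of the modules $\Z[\Z^n/\Lambda_Z]$ over the orbits of prime divisors $Z$, and $\gamma$ involves finitely many orbits. Poincar\'e duality for $\Z^n$ and Shapiro's lemma give
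\[
H^1(\Z^n,\Z[\Z^n/\Lambda_Z])\cong H_{n-1}(\Lambda_Z,\Z).
\]
By \eqref{stab}, this vanishes unless $Z$ is linear.

A linear prime divisor is the divisor of $\theta(tx^w;p)$ for a primitive $w$, and its stabiliser is $\ker w$. Inflation along $w$ identifies the group above with $H^1(\Z,\Z[\Z])=\Z$, because $\Z[\Z]$ has no non-zero invariants. By \eqref{gamma}, a generator is given by the divisors of the ratios of $\Gamma(tx^w)$. We call this a gamma cocycle. Hence $\gamma$ is an integer combination of gamma cocycles plus the coboundary $\partial D$ of a divisor $D$.

\emph{Step 2: $D$ can be taken principal.} In this step we write $E$ additively. Let $\iota_j:E\to E^n$ be the $j$th coordinate axis and let $\Sigma:\Pic E\to E$ be the sum map. For a divisor-valued cocycle $\delta$, put
\[
s_{ij}(\delta)=\Sigma\iota_j^*\delta_{e_i}-\Sigma\iota_i^*\delta_{e_j}.
\]
Then $s_{ij}(\gamma)=0$, since $\gamma$ has principal values. For a gamma cocycle $\delta$ of direction $w$, the divisor $\delta_{e_i}$ is the pullback under $w$ of a divisor of degree $w_i$ supported on a fixed orbit $z+\Z\eta$. As $\Sigma\circ[m]^*=m\Sigma$, we get $\Sigma\iota_j^*\delta_{e_i}\in w_iw_jz+\Z\eta$, and so $s_{ij}(\delta)\in\Z\eta$. Therefore $s_{ij}(\partial D)\in\Z\eta$.

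The homomorphism $E^n\to\Pic^0(E^n)=E^n$ attached to $D$ is a Hermitian matrix $(a_{ij})$ over $\operatorname{End}E\subseteq\C$ \cite[\S20]{Mu}, and $s_{ij}(\partial D)=(a_{ji}-a_{ij})\eta$. A non-zero endomorphism has finite kernel, so $a_{ji}-a_{ij}$ is an integer. It is also purely imaginary, so it vanishes. Thus $(a_{ij})$ is a symmetric integer matrix.

Such a matrix is an integer combination of the matrices $ww^T$ with $w=e_i$ or $w=e_i+e_j$. Up to sign, these are the matrices attached to divisors of direction $w$. Moreover $\Pic^0(E^n)$ is generated by differences of linear divisors. Hence $D$ is the sum of a principal divisor $\operatorname{div}R$ and an integer combination of linear divisors. By \eqref{gamma}, the coboundary of a linear divisor is a difference of two gamma cocycles.

\emph{Step 3: the units.} After dividing $\Phi$ by $R$ and by integer powers of functions $\Gamma(tx^w)$, we obtain a function whose ratios $g_\lambda$ have no zeros or poles on $(\C^*)^n$. Write $g_\lambda=x^{\nu_\lambda}e^\phi$ with $\phi$ holomorphic. Each $g_\lambda(p^{e_i}x)/g_\lambda(x)$ is a constant times a monomial. Comparing winding numbers shows that $\phi(p^{e_i}x)-\phi(x)$ is constant. The Laurent expansion then shows that $\phi$ is constant.

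So $g_\lambda=c_\lambda x^{\nu_\lambda}$. The cocycle relation shows that $\nu$ is additive in $\lambda$ and that $q^{\nu_\lambda\cdot\mu}=q^{\nu_\mu\cdot\lambda}$. Thus $\nu$ is a symmetric integer matrix. The function $\theta(x^w;q)$ has matrix $-ww^T$, so we can remove $\nu$ by dividing by powers of such functions. We can remove the remaining constants using $\theta(x_i;q)/\theta(cx_i;q)$, which $\sigma_i$ multiplies by $c$. What is left is $q$-elliptic. By \eqref{gamma}, all the theta functions and reciprocals used are products of gamma functions.

(ii) Put $\Phi_0=\Phi/R$. This is a term, and the divisors of its ratios $h^0_\lambda$ have linear components. Suppose that the poles of $R$ are linear. A linear divisor has only $O(N+1)$ translates under $B_N$. By \eqref{gamma}, the polar divisors of $R(q^\lambda x)h^0_\lambda(x)$, $\lambda\in B_N$, are therefore bounded by a divisor $\Delta_N$ as in Lemma \ref{rankone}. So $M(\Phi)$ is holonomic. In particular $M(\Phi_0)$ is always holonomic.

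Now suppose that $R$ has a pole along a non-linear prime divisor with generic point $\zeta$. The stalk of $M(\Phi_0)$ at $\zeta$ is $\O_\zeta\Phi_0$. Hence $\zeta$ is an associated point of $(M(\Phi)+M(\Phi_0))/M(\Phi_0)$. By Proposition \ref{bernstein}, this quotient of $M(\Phi)$ is not holonomic.
\end{proof}

\subsection{Integrals}
Fix non-zero $w_1,\dots,w_s\in\Z^n$. For $t\in(\C^*)^s$ put $\Gamma_t(x)=\prod_j\Gamma(t_jx^{w_j})$, and write $w\lambda=(w_j\cdot\lambda)_j\in\Z^s$. Let $\mathcal{R}$ be the set of non-zero $\beta\in\N^s$ with $\sum\beta_jw_j=0$. We call $t$ \textbf{non-resonant} if
\[
t^\beta\notin p^{-\N}q^\Z\qquad\text{for all }\beta\in\mathcal{R}.
\]
For $\psi(x,t)$ holomorphic on $(\C^*)^{n+s}$ and $0<|t_j|<1$, put
\[
J[\psi](t)=\int_{|x_1|=\dots=|x_n|=1}\psi(x,t)\,\Gamma_t(x)\,\frac{dx_1\cdots dx_n}{x_1\cdots x_n}.
\]
The meromorphic continuation of such integrals is studied by Rains \cite[\S10]{Ra2}. We prove the version that we need.

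\begin{lem}\label{continuation}
The function $J[\psi]$ extends meromorphically to $(\C^*)^s$. At a non-resonant point $t$ it is holomorphic, and its value depends only on $\psi(\cdot,t)$.
\end{lem}
\begin{proof}
Fix $\rho>1$, and let $\rho'$ be large. Write $\Gamma(z)=g(z)/\prod_l(1-b_lz)$, with finitely many $b_l\in p^\N q^\N$ and $g$ holomorphic on $0<|z|<\rho'$. The integrand then has a denominator $\prod_\alpha(1-z_\alpha)$, where each $z_\alpha$ has the form $b_lt_jx^{w_j}$.

Suppose that some non-trivial product $\prod z_\alpha^{m_\alpha}$, with $m_\alpha\in\N$, is independent of $x$. It equals $bt^\beta$, with $b\in p^\N q^\N$ and $\beta\in\mathcal{R}$. As a polynomial in the $z_\alpha$, the element $1-bt^\beta$ lies in the ideal generated by the $1-z_\alpha$. So the integral is $(1-bt^\beta)^{-1}$ times a sum of integrals with fewer factors in the denominator.

Repeating this, we reduce to denominators admitting no such product. By Gordan's lemma there is then $\xi\in\mathbb{R}^n$ with $w_j\cdot\xi\geq1$ for all $w_j$ occurring in the denominator. We can take $\xi$ from a finite set depending only on $w_1,\dots,w_s$. Move the torus through $|x_i|=e^{-\tau\xi_i}$, for $0\leq\tau\leq\log\rho$. If $\rho'$ is large enough, the numerator is holomorphic on all these tori whenever $0<|t_j|<\rho$. For $|t_j|<1$ we cross no pole. On the last torus, $|z_\alpha|<1$ whenever all $|t_j|<\rho$. This continues the integral to $0<|t_j|<\rho$, by a formula with the stated properties.
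\end{proof}

Let $V_t$ be the space of functions $\psi(x)\Gamma_{q^at}(x)$, with $a\in\Z^s$ and $\psi$ holomorphic on $(\C^*)^n$. The identities
\[
J[\psi](q^{e_j}t)=J[\theta(t_jx^{w_j};p)\psi](t),\qquad J[\psi](t)=J[\psi(q^\lambda x)](q^{w\lambda}t)
\]
hold for small $t$, by \eqref{gamma} and Cauchy's theorem. So they hold for every non-resonant $t$. For such $t$, the first identity shows that
\[
J_t(\psi\Gamma_{q^at})=J[\psi](q^at)
\]
is a well-defined linear functional on $V_t$. The second shows that $J_t$ is invariant under the shifts $\sigma_i$.

Now let the parameters be $t_j(y)=c_jy^{v_j}$, with $y\in(\C^*)^r$, $c_j\in\C^*$ and $v_j\in\Z^r$. Let $\Psi(x)$ be a non-zero finite product of functions $\theta(ax^u;p)$ and $\theta(ax^u;q)$. Put
\[
\Phi(x,y)=\Psi(x)\Gamma_{t(y)}(x),\qquad I(y)=J[\Psi](t(y)).
\]
We call $I$ an \textbf{elliptic hypergeometric integral}. It is \textbf{balanced} if all the ratios
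\[
h_{\lambda,\kappa}=\Phi(q^\lambda x,q^\kappa y)/\Phi(x,y)
\]
are $p$-elliptic in $x$. It is \textbf{non-resonant} if $t(y)$ is non-resonant for some $y$. Then $t(y)$ is non-resonant outside a countable union of hypersurfaces, and $I$ is meromorphic on $(\C^*)^r$.

Up to factors independent of $x$, the integrands of superconformal indices \cite{DO} have this shape. There $\Psi=\prod_{\alpha>0}\theta(x^\alpha;p)\theta(x^{-\alpha};q)$, the product being over the positive roots of the gauge group, and $c_j=(pq)^{r_j/2}$. If the $r_j$ are positive rational numbers, then $t(1)$ is non-resonant, since $p$ and $q$ are multiplicatively independent.

Let $\K$ be the field generated by the $p$-elliptic functions of $y$ and the functions $\theta(ay^v;p)$.

\begin{thm}\label{integrals}
If $I$ is balanced and non-resonant, then the functions $I(q^\kappa y)$, $\kappa\in\Z^r$, span a finite-dimensional $\K$-vector space.
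\end{thm}
\begin{proof}
Functions of $x$ and functions of $y$ are linearly disjoint over $\C$, so $\K(E^n)$ is a field of meromorphic functions of $(x,y)$. Each $h=h_{\lambda,\kappa}$ is the product of a constant, a monomial in $x$ and factors $\theta(ax^uy^v;p)^{\pm1}$. So $h(x,p^\mu y)/h(x,y)$ is a constant times a monomial. Being elliptic in $x$, it is independent of $x$. For general $x_0$, the quotient $h(x,y)/h(x_0,y)$ is therefore elliptic in all variables. Thus $h\in\K(E^n)$.

Consider the difference module
\[
M=\sum_{\lambda,\kappa}\O\,h_{\lambda,\kappa}\Phi\subseteq\K(E^n)\Phi
\]
on $E^n$ over $\K$. By \eqref{gamma}, the polar divisors of the $h_{\lambda,\kappa}$ with $(\lambda,\kappa)\in[-N,N]^{n+r}$ are bounded by a divisor $\Delta_N$ as in Lemma \ref{rankone}. Hence $M$ is holonomic. Its direct image to a point is finite-dimensional by Theorem \ref{stable}, so
\[
\rho=\dim_\K\Bigl(H^0(M)\Big/\sum_i(\sigma_i-1)H^0(M)\Bigr)<\infty.
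\]
For any $\kappa_0,\dots,\kappa_\rho$ we thus have a relation
\begin{equation}\label{telescope}
\sum_{l=0}^\rho a_l(y)\Phi(x,q^{\kappa_l}y)=\sum_{i=1}^n(\sigma_i-1)G_i(x,y),
\end{equation}
with $G_i\in H^0(M)$ and $a_l\in\K$ not all zero.

Cover $E^n$ by finitely many affine open subsets $W$ defined over $\C$. On each of them, $G_i$ is a finite combination of shifts of $\Phi$ with coefficients in $\O(W)\otimes_\C\K$. Take $y$ outside a suitable countable union of hypersurfaces, so that all these coefficients and the $a_l$ are regular at $y$ and $t(y)$ is non-resonant. For $a\in\Z^s$ with sufficiently negative entries, $G_i(\cdot,y)/\Gamma_{q^at(y)}$ is then holomorphic over each $W$. So $G_i(\cdot,y)\in V_{t(y)}$.

Applying $J_{t(y)}$ to \eqref{telescope} gives $\sum_la_l(y)I(q^{\kappa_l}y)=0$. This holds for a dense set of $y$, hence identically.
\end{proof}

The relation \eqref{telescope} is the elliptic form of creative telescoping. Its proof does not use non-resonance.

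\subsection{The rank of twisted cohomology}
Suppose that the $w_j$ span $\mathbb{R}^n$ and that $\Phi=\Gamma_t$ is a term. Let $Z_{j,b}\subset E^n$ be the divisor of $\theta(q^{-b}t_jx^{w_j};p)$, for $b\in\Z$. It is smooth, and for fixed $j$ these divisors are disjoint. We say that $\Phi$ is in \textbf{general position} if divisors $Z_{j,b_j}$, $j\in J$, have a common point only when the $w_j$, $j\in J$, are linearly independent.

Let $P=V_t\cap\C(E^n)\Phi$. The \textbf{twisted cohomology} of $\Phi$ with twist $z\in(\C^*)^n$ is $P/\sum_i(\sigma_i-z_i)P$. Fix $\xi\in\mathbb{R}^n$ with $\mathbb{Q}$-linearly independent coordinates. Call a set $J$ of $n$ indices \textbf{positive} if $\xi$ lies in the cone spanned by the $w_j$, $j\in J$. These vectors are then independent, because $\xi$ lies in no rational hyperplane.

\begin{thm}\label{rank}
If $\Phi$ is in general position, then $P$ is a finitely generated module over $\C[\sigma_1^{\pm1},\dots,\sigma_n^{\pm1}]$ of rank
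\[
\rho=\sum_{J\ \mathrm{positive}}|\det(w_j)_{j\in J}|^3.
\]
In particular, the twisted cohomology has dimension $\rho$ for general $z$.
\end{thm}
\begin{proof}
\emph{Step 1: the module.} For $a\in\Z^s$, let $M_a\subset\C(E^n)\Phi$ be the invertible sheaf of those $\phi$ for which $\phi/\Gamma_{q^{-a}t}$ is holomorphic. Then
\[
M_0=\O\Phi,\qquad M_a=M_{a-e_j}(Z_{j,a_j}),\qquad\lambda M_a=M_{a-w\lambda}.
\]
By Lemma \ref{rankone}, $M=\bigcup_aM_a$ is holonomic. So $P=H^0(M)$ is finitely generated, by the proof of Proposition \ref{proper}.

Let $x$ be a closed point, and let $Z_{j,b_j}$, $j\in J$, be the divisors through it. Their local equations $f_j$ are part of a coordinate system. The stalk $M_x$ is free of rank one, and
\begin{equation}\label{stalk}
(M_a)_x=\Bigl(\prod_{j\in J,\ a_j<b_j}f_j\Bigr)M_x.
\end{equation}
Call $x$ a positive vertex if $J$ is positive. For such $J$, let $\delta=|\det(w_j)_{j\in J}|$. The tuples $(b_j)_{j\in J}$ fall into $\delta$ free orbits under $\Z^n$, and each tuple gives $\delta^2$ points of $E^n$. So there are exactly $\rho$ orbits of positive vertices.

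\emph{Step 2: the leading quotient.} Fix $a$, and put
\[
F=M_a,\qquad F^+=\sum_{\xi\cdot\lambda>0}\lambda F,\qquad G=F/(F\cap F^+).
\]
We claim that $G$ is the sum of the residue fields at $\rho$ distinct points. At $x$ as above, let $J_0=\{j\in J:a_j\geq b_j\}$. By \eqref{stalk}, $(\lambda F)_x\supseteq F_x$ if and only if $w_j\cdot\lambda\leq a_j-b_j$ for all $j\in J_0$.

If $\xi$ is not in the cone spanned by the $w_j$, $j\in J_0$, then Farkas' lemma gives $\lambda\in\Z^n$ with $\xi\cdot\lambda>0$ and $w_j\cdot\lambda\leq0$ for all $j\in J_0$. In that case $G_x=0$.

Otherwise $J_0=J$ is positive and $F_x=M_x$. The same argument, applied to $J\setminus\{j\}$, shows that $F^+_x$ contains each $f_jM_x$. So $G_x$ has length at most one. By \eqref{stalk}, it is non-zero exactly when $\lambda=0$ maximises $\xi\cdot\lambda$ on
\[
\Pi_x=\{\lambda\in\Z^n:w_j\cdot\lambda\leq a_j-b_j\text{ for all }j\in J\}.
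\]
For every positive vertex, $\xi\cdot\lambda$ has a unique maximiser on $\Pi_x$, since $\xi$ is interior to the cone and has independent coordinates. Moving $x$ in its orbit runs through the integer translates of $\Pi_x$. So exactly one point of each positive orbit has its maximiser at $0$, and at that point $J_0=J$. This proves the claim.

\emph{Step 3: the lower bound.} Take $a=(A,\dots,A)$ with $A$ large. Since the $w_j$ span, $\sum_jZ_{j,0}$ is ample, so $F$ separates any $\rho$ points. Choose $\phi_1,\dots,\phi_\rho\in H^0(F)$ mapping to a basis of $H^0(G)$.

Suppose that their shifts satisfy a non-trivial linear relation. Translate it so that, among the shifts $\lambda$ which occur, $\xi\cdot\lambda$ is minimal at $\lambda=0$. Then a non-trivial combination of the $\phi_l$ lies in $F^+$, a contradiction. Hence $P$ has rank at least $\rho$.

\emph{Step 4: the upper bound.} Let $a$ be arbitrary. There is a finite set $Y$ of vectors $\mu$ with $\xi\cdot\mu>0$ such that $F\cap F^+\subseteq\sum_{\mu\in Y}\mu F$. Fix a large $m$, and put $W_\lambda=H^0(\lambda F\otimes L^m)\subseteq H^0(M\otimes L^m)$. All $W_\lambda$ have the same dimension. Apply \eqref{serre} to the kernel of $\bigoplus_{\mu\in Y}\mu F\to M$. Together with Step 2, this shows that $W_\lambda$ has dimension at most $\rho$ modulo $\sum_{\mu\in Y}W_{\lambda+\mu}$.

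Now add up the spaces $W_\lambda$, $\lambda\in B_N$, in order of decreasing $\xi\cdot\lambda$. All but $O(N^{n-1})$ of these $\lambda$ satisfy $\lambda+Y\subseteq B_N$, and each of those raises the dimension by at most $\rho$. By Corollary \ref{span},
\[
h^0(F_N)\leq h^0(F_N\otimes L^m)\leq\rho|B_N|+O(N^{n-1}).
\]
On the other hand, $\rho'$ independent elements of $P$ lie in $H^0(M_a)$ for some $a$, and they force $h^0(F_N)\geq\rho'|B_N|$. So $\rho'\leq\rho$.
\end{proof}

\section{Further examples and questions}
The hypothesis on $\eta$ is needed. If $\eta$ had finite order, the ideals of finite unions of orbits would give an infinite descending chain of submodules of $\O_E$.

Holonomicity also cannot be detected by the dimensions of fibres at closed points.

\begin{lem}
Over $\C$, there is a finitely generated difference module on $E^2$ which has finite-dimensional fibres at all closed points but is not holonomic.
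\end{lem}
\begin{proof}
Let $Z\subset E^2$ be a smooth irreducible curve of genus at least $2$, and let $M=\Ind\O_Z$. By Faltings' theorem \cite{Fa}, $Z$ meets each orbit of $\Z^2$ in finitely many points. So the fibres of $M$ at closed points are finite-dimensional. Since $Z$ is not linear, Proposition \ref{bernstein} shows that $M$ is not holonomic.
\end{proof}

Theorem \ref{integrals} requires no general position, but Theorem \ref{rank} does. Integrands attached to root systems are often not in general position, and their integrals involve only the trivial twist and the Weyl-invariant classes. The rank is known for several families of type $BC_n$ \cite{RS,IN}.

\begin{ques}
Is there a combinatorial formula for the dimension of the space in Theorem \ref{integrals}, for an arbitrary compact group and representation?
\end{ques}

Finally, our proof of \eqref{telescope} does not control the poles of the functions $G_i$.

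\begin{ques}
Can a relation \eqref{telescope} of minimal length be found by an algorithm?
\end{ques}

\begin{thebibliography}{99}
\bibitem{AP} S.~A. Abramov and M. Petkov\v{s}ek, \emph{On the structure of multivariate hypergeometric terms}, Adv. in Appl. Math. 29 (2002).
\bibitem{Ao} K. Aomoto, \emph{Finiteness of a cohomology associated with certain Jackson integrals}, Tohoku Math. J. 43 (1991).
\bibitem{AV} M. Artin and M. Van den Bergh, \emph{Twisted homogeneous coordinate rings}, J. Algebra 133 (1990).
\bibitem{Be} I.~N. Bernstein, \emph{The analytic continuation of generalized functions with respect to a parameter}, Funct. Anal. Appl. 6 (1972).
\bibitem{Bo} A. Bode, \emph{Holonomic $\wideparen{\mathcal{D}}$-modules on rigid analytic spaces}, arXiv preprint (2025).
\bibitem{Ca} D. Caro, \emph{$\mathcal{D}$-modules arithm\'etiques surcoh\'erents. Application aux fonctions $L$}, Ann. Inst. Fourier 54 (2004).
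\bibitem{CK} S. Chen and C. Koutschan, \emph{Proof of the Wilf--Zeilberger conjecture for mixed hypergeometric terms}, J. Symbolic Comput. 93 (2019).
\bibitem{DO} F.~A. Dolan and H. Osborn, \emph{Applications of the superconformal index for protected operators and $q$-hypergeometric identities to $\mathcal{N}=1$ dual theories}, Nuclear Phys. B 818 (2009).
\bibitem{Fa} G. Faltings, \emph{Diophantine approximation on abelian varieties}, Ann. of Math. 133 (1991).
\bibitem{GL} S. Garoufalidis and T.~T.~Q. L\^e, \emph{A survey of $q$-holonomic functions}, Enseign. Math. 62 (2016).
\bibitem{IN} M. Ito and M. Noumi, \emph{A determinant formula associated with the elliptic hypergeometric integrals of type $BC_n$}, J. Math. Phys. 60 (2019).
\bibitem{LS} F. Loeser and C. Sabbah, \emph{\'Equations aux diff\'erences finies et d\'eterminants d'int\'egrales de fonctions multiformes}, Comment. Math. Helv. 66 (1991).
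\bibitem{MR} J.~C. McConnell and J.~C. Robson, \emph{Noncommutative Noetherian rings}, Graduate Studies in Mathematics 30, Amer. Math. Soc., 2001.
\bibitem{Mu} D. Mumford, \emph{Abelian varieties}, Oxford University Press, 1970.
\bibitem{Ra1} E.~M. Rains, \emph{Recurrences for elliptic hypergeometric integrals}, Rokko Lectures in Mathematics 18 (2005).
\bibitem{Ra2} E.~M. Rains, \emph{Transformations of elliptic hypergeometric integrals}, Ann. of Math. 171 (2010).
\bibitem{Ra3} E.~M. Rains, \emph{The noncommutative geometry of elliptic difference equations}, arXiv preprint (2016).
\bibitem{RS} E.~M. Rains and V.~P. Spiridonov, \emph{Determinants of elliptic hypergeometric integrals}, Funct. Anal. Appl. 43 (2009).
\bibitem{Ru} S.~N.~M. Ruijsenaars, \emph{First order analytic difference equations and integrable quantum systems}, J. Math. Phys. 38 (1997).
\bibitem{Sa} C. Sabbah, \emph{Syst\`emes holonomes d'\'equations aux $q$-diff\'erences}, in: $D$-modules and microlocal geometry (Lisbon, 1990), de Gruyter, 1993.
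\bibitem{Sato} M. Sato, \emph{Theory of prehomogeneous vector spaces (algebraic part)}, notes by T. Shintani, translated by M. Muro, Nagoya Math. J. 120 (1990).
\bibitem{Sp1} V.~P. Spiridonov, \emph{Essays on the theory of elliptic hypergeometric functions}, Russian Math. Surveys 63 (2008).
\bibitem{Sp2} V.~P. Spiridonov, \emph{Elliptic hypergeometric terms}, arXiv preprint (2010).
\bibitem{WZ} H.~S. Wilf and D. Zeilberger, \emph{An algorithmic proof theory for hypergeometric (ordinary and ``$q$'') multisum/integral identities}, Invent. Math. 108 (1992).
\end{thebibliography}
\end{document}
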